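\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Finite jet determination of CR mappings]{Finite jet determination of CR mappings at nonminimal and singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\C^N$ be a connected real-analytic generic submanifold which is minimal at some point, and let $H$ be a holomorphic map sending $M$ into an arbitrary real-analytic set $M'\subset\C^{N'}$. We prove that $H$ is determined, among formal maps, by a finite jet at every point of $M$ if and only if it has no formal holomorphic deformation at generic points. The jet order is then bounded on compact sets, and the conclusion persists at the points of the closure of a subanalytic source. For real-algebraic targets the order can be chosen independently of the map. We show that this fails for strictly pseudoconvex real-analytic targets.
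\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the following uniqueness problem, which is essentially the first question in Rothschild's survey \cite{R}.

\begin{ques}\label{q}
Let $H$ be a holomorphic map sending a real-analytic submanifold $M\subset\C^N$ into a real-analytic set $M'\subset\C^{N'}$. When is $H$ determined, among all such maps, by a jet of finite order at $p\in M$? Is this order locally bounded in $p$?
\end{ques}

The case $H={\rm Id}$ is the finite jet determination problem for local CR automorphisms. For Levi-nondegenerate hypersurfaces $2$-jets suffice \cite{CM}. In general $M$ has to be holomorphically nondegenerate, that is, no nonzero germ of a holomorphic vector field may be tangent to it. Baouendi, Mir and Rothschild \cite{BMR} proved that this condition is sufficient at \emph{minimal} points, in any codimension. At essentially finite minimal points, a locally bounded order was obtained in \cite{LM2}.

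At nonminimal points the Segre sets do not fill an open set, and other methods are needed. Ebenfelt, Lamel and Zaitsev \cite{ELZ} treated hypersurfaces in $\C^2$ using singular differential equations. Lamel and Mir \cite{LM1} proved, by means of a blow-up, that the automorphisms of a connected real-analytic hypersurface of $\C^N$ which is Levi-nondegenerate somewhere are determined by a finite jet at each point. Juhlin \cite{J} obtained this for all holomorphically nondegenerate hypersurfaces.

For maps of positive codimension, the general results known to us require a minimal source and an algebraic target. Mir and Zaitsev \cite{MZ} dealt with spheres, and Lamel and Mir \cite{LM4} and Lamel, Mir and Rond \cite{LMR} with Nash targets.

Here we answer Question~\ref{q} with neither restriction, and we allow singular base points. Throughout the paper we assume:
\begin{itemize}
\item[(A)] $M$ is a real-analytic generic submanifold of an open set $\Omega\subset\C^N$, it is subanalytic in $\Omega$, and its minimal points are dense in $M$. The set $M'$ is a closed real-analytic subset of an open set $\Omega'\subset\C^{N'}$.
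\end{itemize}
We write $\overline M$ for the closure of $M$ in $\Omega$. Every connected real-analytic generic submanifold that is minimal at one point satisfies (A), with $\overline M=M$ for a suitable $\Omega$. The next notion is a variant of the formal holomorphic deformations of \cite{LM3}.

\begin{defin}
A holomorphic map $H$ sending $M$ into $M'$ is \emph{flexible} at $q\in M$ if there is a formal map $U(Z,s)$ at $(q,0)\in\C^N\times\C$ sending $M\times\C$ into $M'$, such that $U(Z,0)=H(Z)$ and $U(q,s)$ is not constant. We call $H$ \emph{generically inflexible} if $M$ has a dense open subset at no point of which $H$ is flexible.
\end{defin}

We can now state the main theorem.

\begin{thm}\label{t:main}
Assume {\rm (A)}, and let $H\colon\Omega\to\Omega'$ be holomorphic with $H(M)\subset M'$. The following are equivalent.
\begin{enumerate}
\item[(i)] $H$ is generically inflexible.
\item[(ii)] For every compact set $K\subset\overline M$ there is an integer $k$ with the following property. If $p\in K$ and $G$ is a formal map at $p$ sending $M$ into $M'$ with $j^k_pG=j^k_pH$, then $G=H$.
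\end{enumerate}
\end{thm}

No assumption is made on the rank of $H$, on the dimensions, or on the geometry of $M'$. The identity map gives the following.

\begin{cor}\label{c:aut}
Let $X$ be a closed real-analytic subset of $\Omega$. Let $M$ be an open subset of $X$ which satisfies {\rm (A)} and is holomorphically nondegenerate at each point. For every compact set $K\subset\overline M$ there is $k$ such that, for all $p\in K$, the germs of biholomorphisms of $(\C^N,p)$ preserving $X$ are determined by their $k$-jets at $p$.
\end{cor}

For a hypersurface $X=M$, this contains the main theorem of \cite{LM1} and the real-analytic case of Juhlin's theorem, with an order that is locally bounded in $p$. It also covers higher codimension, singular points of $X$, and CR singularities.

Let $\mathcal E\subset M'$ be the set of points through which there passes a complex curve contained in $M'$.

\begin{cor}\label{c:curves}
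Let $H$ be as in Theorem~{\rm\ref{t:main}} and $p\in\overline M$. If $H$ does not send the germ $(M,p)$ into $\mathcal E$, then $H$ is determined by a finite jet at $p$ among all formal maps sending $M$ into $M'$.
\end{cor}

The integer $k$ in Theorem~\ref{t:main} depends on $H$. Example~\ref{ex} shows that this is unavoidable, even when $M'$ is a strictly pseudoconvex hypersurface. For algebraic targets the dependence disappears, as it does for minimal sources in \cite{LM4,LMR}.

\begin{thm}\label{t:alg}
Assume {\rm (A)}, with $M'\subset\C^{N'}$ real-algebraic. For every compact set $K\subset\overline M$ there is $k$ such that, for all $p\in K$, two generically inflexible germs at $p$ of holomorphic maps sending $M$ into $M'$ coincide as soon as their $k$-jets at $p$ do.
\end{thm}

The proof of Theorem~\ref{t:main} is by contradiction, and gives no effective value of $k$. Suppose that maps $G_\nu\ne H$ agree with $H$ to order $\nu$ at points $p_\nu$. As in \cite{LM1}, we first pull everything back by a resolution of the source. We then pass to a limit of the differences $G_\nu-H$ in a nonarchimedean differential field. This limit can be studied at the \emph{generic} point of $M$, where Segre chains are available. Either it produces a deformation of $H$, or its leading part depends algebraically on its constants of integration. The second alternative is impossible for a function that behaves like a power with infinitely large exponent.

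Our reflection argument is an algebraic form of the double reflection of Diederich and Forn{\ae}ss \cite{DF} and Forstneri\v c \cite{F}. The idea of algebraic dependence on constants goes back to Painlev\'e. Other aspects of the jet determination problem are surveyed in \cite{LM5}.

Notation is fixed in \S\ref{s:not}. In \S\ref{s:refl} we prove the reflection argument over a valued field. In \S\ref{s:desc} we show how a deformation over a differential field gives deformations at points of $M$. These two sections are independent of each other. The resolution, the limit and the proofs of the results above are in \S\ref{s:final}.

\section{Notation}\label{s:not}

Let $n$ be the CR dimension of $M$ and $m=N+n$ its dimension. Let $G$ be a formal map at $p\in\overline M$ with $G(p)\in M'$, and let $\rho'$ be a real-valued real-analytic function near $G(p)$ with zero set $M'$. We say that $G$ \emph{sends $M$ into $M'$} if $\rho'(G\circ\gamma,\overline{G\circ\gamma})=0$ for every real-analytic arc $\gamma$ with $\gamma(0)=p$ and $\gamma(\tau)\in M$ for small $\tau>0$. By Artin's approximation theorem this does not depend on $\rho'$. It is the usual notion if $p\in M$, and it holds for holomorphic germs mapping $M$ into $M'$.

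\subsection{Charts and fields}
A \emph{chart} is a real-analytic map $\pi\colon W\to\Omega$ of generic rank $m$ on a ball $W\subset\R^m_x$, together with a nonempty open set $S\subset W$ such that $\pi(S)\subset M$. Let $L$ be the fraction field of the ring of complex-valued real-analytic functions on $W$. Write $f^*$ for the conjugate of $f$, and $Z_1,\dots,Z_N\in L$ for the components of $\pi$.

Since $M$ is generic, we may number the coordinates so that the differentials of $Z_1,\dots,Z_N,Z_1^*,\dots,Z_n^*$ form a basis over $L$. The dual basis consists of commuting vector fields $\partial_{Z_1},\dots,\partial_{Z_N},D_1,\dots,D_n$ with coefficients in $L$. The $D_j$ are the CR vector fields, and $D_j^*$ are their conjugates. We write $Df=0$ if all $D_jf$ vanish.

A \emph{$*$-field} is a field $\Bbbk\supset L$ with commuting derivations $\partial_j$ extending $\partial/\partial x_j$, and an involution $*$ which extends conjugation and commutes with them. Its Taylor homomorphism is
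\[
T\colon\Bbbk\to\Bbbk[[\xi]],\qquad Tf=\sum_\alpha(\partial^\alpha f)\,\xi^\alpha/\alpha!.
\]
Taylor's formula in the coordinates $Z,Z_1^*,\dots,Z_n^*$ shows that
\begin{equation}\label{e:taylor}
Df=0\quad\Longrightarrow\quad Tf=\sum_\alpha(\partial_Z^\alpha f)(TZ-Z)^\alpha/\alpha!\quad\text{and}\quad D\partial_Z^\alpha f=0 .
\end{equation}
An \emph{$S$-ordering} of $\Bbbk$ is an ordering of the fixed field of $*$ such that any finitely many real-analytic functions on $W$ that are positive in the ordering are simultaneously positive at some point of $S$.

\subsection{Isotropic ideals}
Let $y,\eta$ be $N'$-tuples of variables. Derivations and $*$ act on series through their coefficients. Fix $r\in\Bbbk[[y,\eta]]$ which is \emph{Hermitian}, that is, $r^*(\eta,y)=r(y,\eta)$. The main example is the series \emph{attached to $H$},
\begin{equation}\label{e:r}
r(y,\eta)=\rho'\bigl(H\circ\pi+y,\,(H\circ\pi)^*+\eta\bigr)\in L[[y,\eta]],
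\end{equation}
where $W$ is so small that one defining function $\rho'$ serves on $H(\pi(W))$.

For an ideal $J\subset\Bbbk[[y]]$, let $J^*\subset\Bbbk[[\eta]]$ be its conjugate, written in the variables $\eta$. We write $J_1\perp J_2$ if $r\in(J_1,J_2^*)$. This relation is symmetric. We call $J$
\begin{itemize}
\item \emph{CR} if $D_jJ\subset J$ for all $j$;
\item \emph{isotropic} (for $r$) if it is CR and $J\perp J$;
\item \emph{large} if $\dim_\Bbbk\Bbbk[[y]]/J=\infty$.
\end{itemize}

Order monomials by degree and then lexicographically. Let $\mathcal B$ be the set of exponents that are not the least exponent of an element of $J$. By the formal division theorem, each series is congruent modulo $J$ to a unique series supported in $\mathcal B$, its remainder, whose order is not smaller. The differences between monomials and their remainders generate $J$, and can be computed in any subfield over which $J$ is generated. Dividing by $J^*$, we write
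\begin{equation}\label{e:c}
r\equiv\sum_{\beta\in\mathcal B}c_\beta(y)\,\eta^\beta\pmod{J^*}.
\end{equation}
Each $c_\beta$ is a \emph{finite} linear combination of the coefficients of $r$, viewed as a series in $\eta$. Let $J^\perp$ be the ideal generated by all the $D^\alpha c_\beta$.

\begin{lem}\label{l:ideals}
{\rm (a)} A CR ideal is generated by series whose coefficients are killed by $D$.

{\rm (b)} $J^\perp$ is the smallest CR ideal orthogonal to $J$.

{\rm (c)} If $J$ is isotropic, then $J^{\perp\perp}$ is isotropic and contained in $J$.
\end{lem}

\begin{proof}
(a) Applying $D_j$ to one of the generators above gives an element of $J$ supported in $\mathcal B$, which must be zero.

(b) The $\eta^\beta$ with $\beta\in\mathcal B$, $|\beta|<l$, form a basis of $\Bbbk[[\eta]]/(J^*+(\eta)^l)$. By Krull's intersection theorem, $J_1\perp J$ if and only if $J_1$ contains every $c_\beta$.

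(c) By (b), both $J^\perp$ and $J^{\perp\perp}$ are contained in $J$. Since $\perp$ reverses inclusions, $J^\perp\subset J$ gives $J^\perp\subset J^{\perp\perp}$. Hence $J^{\perp\perp}\perp J^\perp$ implies $J^{\perp\perp}\perp J^{\perp\perp}$.
\end{proof}

\section{Reflection over a valued differential field}\label{s:refl}

In this section $\Lambda$ is a $*$-field, complete for a nonarchimedean absolute value that is trivial on $L$ and satisfies $|f^*|=|f|$ and $|\partial_jf|\le|f|$. Its residue field $\kappa$ is again a $*$-field.

Let $r\in L[[y,\eta]]$ be Hermitian. A \emph{solution} is a vector $u\in\Lambda^{N'}$ with
\[
Du=0,\qquad r(u,u^*)=0 .
\]
Here we require $|u|<1$, except when $r$ is a polynomial and the absolute value is trivial. Put $r_u(y,\eta)=r(u+y,u^*+\eta)$. We call $u$ \emph{firm} if $r_u$ has no large isotropic ideal in $\Lambda[[y]]$.

\begin{defin}
A series $f\in\kappa[[\xi]]$ has \emph{finite rank} if there is an integer $e$ with the following property. For any field $\Bbbk'\supset L$ and any $L$-embeddings $\iota_0,\dots,\iota_e\colon\kappa\to\Bbbk'$, the series $\iota_0f,\dots,\iota_ef$ are algebraically dependent over $\Bbbk'$.
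\end{defin}

Our aim is to prove the following two statements.

\begin{prop}\label{p:rank}
Let $g\ne0$ be a component of a firm solution, or of the difference of two firm solutions. Then the reduction of $Tg/g$ in $\kappa[[\xi]]$ has finite rank.
\end{prop}

\begin{prop}\label{p:spec}
If some solution $u$ with $|u|<1$ is not firm, then $r$ has a large isotropic ideal in $\kappa[[y]]$.
\end{prop}

We start with a standard fact about valued fields.

\begin{lem}\label{l:der}
Let $\K$ be an algebraically closed, spherically complete nonarchimedean field of residue characteristic zero, and $E$ a subfield. Let $b\in\K$, $|b|\le1$, have residue transcendental over the residue field of $E$. Then $\K$ has a derivation $\nabla$ with $\nabla E=0$, $\nabla b=1$ and $|\nabla a|\le|a|$ for all $a$.
\end{lem}

\begin{proof}
The absolute value on $E(b)$ is the Gauss norm, so $d/db$ satisfies the inequality there. Take a maximal extension $\nabla\colon F\to\K$ that satisfies it. By continuity $F$ is complete.

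Suppose $F$ is not algebraically closed. As the residue characteristic is zero, $F$ has a proper finite extension $F(a)$ which is either unramified, or has $a^l\in F$ with $|a|$ of order $l$ modulo $|F^\times|$. In the first case take $a$ to lift a generator of the residue extension. In both cases $|\nabla a|\le|a|$, and the first $[F(a):F]$ powers of $a$ form an orthogonal basis. So the inequality extends, a contradiction.

Suppose now that $c\in\K\setminus F$. The closed balls with centre $\nabla a$ and radius $|c-a|$, for $a\in F$, meet pairwise. Choose $\nabla c$ in their intersection. Then $|\nabla(c-a)|\le|c-a|$ for all $a\in F$. Factoring rational functions into linear factors extends the inequality to $F(c)$. Hence $F=\K$.
\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{p:rank}}]
\emph{Step 1: Segre chains.} Let $d=N-n$ and $\ell=d+2$. Let $t=(t^1,\dots,t^\ell)$, each $t^j$ being an $n$-tuple of variables. Put $X^j=D$ for odd $j$ and $X^j=D^*$ for even $j$. Define homomorphisms $\sigma_j\colon\Lambda\to\Lambda[[t]]$ by
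\[
\sigma_0f=f,\qquad\sigma_jf=\sum_\alpha\sigma_{j-1}\bigl((X^j)^\alpha f\bigr)\,(t^j)^\alpha/\alpha!.
\]
They are isometries into the ring $\mathcal A$ of series with bounded coefficients, equipped with the supremum norm. This norm is multiplicative, being the limit of the Gauss norms of radii tending to $1$. Moreover, $\sigma_j(L)\subset L[[t]]$, and $\sigma_j=\sigma_{j-1}$ on $\ker X^j$.

We have $\sigma_\ell f=(Tf)\circ\Gamma$, where $\Gamma=\sigma_\ell x-x\in L[[t]]^m$. At a general point $x\in S$, the map $x+\Gamma(t)$ parametrizes the endpoints of the Segre chains of length $\ell$ issuing from $x$ in the complexification of $M$. We may take $\pi(x)$ minimal. At a minimal point the iterated Segre map of order $d+1$ has generic rank $N$ \cite{BER2}, and one more step adds $n$ to the rank. Thus $\Gamma$ has generic rank $m$. Consequently composition with $\Gamma$ is injective on power series over any extension of $L$.

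\emph{Step 2: propagation.} Let $\K$ be an algebraically closed, spherically complete extension of the fraction field of $\mathcal A$. Let $E\subset\K$ be the subfield generated by $\Lambda$ and $L[[t]]$. Let $\nabla$ be a derivation of $\K$ that kills $E$ and satisfies $|\nabla a|\le|a|$. Put
\[
B=\K[[\xi]],\qquad T_j=\sigma_j\circ T\colon\Lambda\to B .
\]
We claim that every firm solution $u$ satisfies
\begin{equation}\label{e:claim}
\nabla T_ju=0,\qquad0\le j\le\ell .
\end{equation}

Note that $\nabla$ kills $T_j(L)$. For fixed $j$, let a vector field $\sum a_k\partial_k$ with $a_k\in L$ act on $B$ as $\sum T_j(a_k)\partial/\partial\xi_k$. This action commutes with $\nabla$ and is compatible with $T_j$.

For $j\ge1$ there is a $\K$-automorphism $\phi_j$ of $B$, commuting with $\nabla$, such that
\begin{equation}\label{e:phi}
\phi_jT_{j-1}f=T_jf\qquad\text{whenever }X^jf=0 .
\end{equation}
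Indeed, let $j$ be odd and $w=(Z,Z_1^*,\dots,Z_n^*)$. For each $i$, the series $T_iw-\sigma_iw$ form a coordinate system of $B$ killed by $\nabla$. Let $\phi_j$ send the system for $i=j-1$ to the one for $i=j$. Then \eqref{e:phi} follows from \eqref{e:taylor}. For even $j$, use $w^*$ instead.

We prove \eqref{e:claim} by induction. It holds for $j=0$ because $\Lambda\subset E$. For odd $j$ the inductive step is \eqref{e:phi}.

Let $j$ be even. For the series $r_u$ the ideal $(y)$ is isotropic. Put $I=((y)^\perp)^*$ and $J=(y)^{\perp\perp}$. Then $I$ is generated by the series $(D^*)^\alpha r_u(0,\eta)$. The ideal $J$ is generated by the $D^\alpha c_\beta$, where $r_u\equiv\sum_{\beta\in\mathcal B}c_\beta\eta^\beta$ modulo $I$ as in \eqref{e:c}. By Lemma~\ref{l:ideals}(c) and firmness, $J$ lies between $(y)$ and a power of $(y)$.

For $i=j-1,j$, let $I_i\subset B[[\eta]]$ be generated by $T_iI$, and consider the derivations
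\begin{gather*}
\delta_i=\nabla-(\nabla T_iu)\cdot\partial_y,\qquad\delta_i'=\nabla-(\nabla T_iu^*)\cdot\partial_\eta,\\
\Delta_i=\nabla-(\nabla T_iu)\cdot\partial_y-(\nabla T_iu^*)\cdot\partial_\eta .
\end{gather*}
Since $Du=0$, the derivation $\delta_i$ commutes with $D$, and $\delta_i'$ commutes with $D^*$. Further, $\Delta_i$ kills $T_i(L)$, $T_iu+y$ and $T_iu^*+\eta$. By continuity of $T_i$ and $\nabla$,
\begin{equation}\label{e:Delta}
\Delta_i(T_ir_u)=0 .
\end{equation}

Take $i=j-1$, use $\nabla T_{j-1}u=0$, and set $y=0$. We find that $\delta'_{j-1}$ kills $T_{j-1}r_u(0,\eta)$. Hence it kills the generators of $I_{j-1}$ and preserves this ideal. By Lemma~\ref{l:ideals}(a), $I$ has generators with coefficients in $\ker D^*$, and also $D^*u^*=0$. By \eqref{e:phi}, $\phi_j$ therefore carries $I_{j-1}$ to $I_j$ and $\delta'_{j-1}$ to $\delta'_j$. So $\delta_j'$ preserves $I_j$.

Now apply $\Delta_j$ to the congruence $T_jr_u\equiv\sum_{|\beta|\le l}T_j(c_\beta)\eta^\beta$, which holds modulo $(I_j,(\eta)^{l+1})$. By \eqref{e:Delta},
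\[
\sum_{|\beta|\le l}\delta_j(T_jc_\beta)\,\eta^\beta+\sum_{|\beta|\le l}T_j(c_\beta)\,\delta_j'(\eta^\beta)\equiv0\pmod{(I_j,(\eta)^l)}.
\]
The quotient of $B[[y,\eta]]$ by this ideal is free over $B[[y]]$ on the $\eta^\beta$ with $\beta\in\mathcal B$, $|\beta|<l$. As $l$ is arbitrary, each $\delta_j(T_jc_\beta)$ lies in the ideal generated by the $T_jc_\gamma$. Since $\delta_j$ commutes with $D$, it preserves the ideal $T_j(J)B[[y]]$. In characteristic zero it then preserves the radical of this ideal, which is $(y)$. Thus $-\nabla T_ju=\delta_jy$ lies in $(y)$, and so vanishes. This proves \eqref{e:claim}.

\emph{Step 3: reduction.} By \eqref{e:claim}, the element $b=\sigma_\ell(g)/g\in\mathcal A$, of norm one, is killed by every such $\nabla$. By Lemma~\ref{l:der}, its residue is algebraic over the residue field of $E$.

Let $f_1,\dots,f_e\in L[[t]]$ be linearly independent over $L$. They remain so over $\kappa$, whence $|\sum a_hf_h|=\max|a_h|$ for $a_h\in\Lambda$. Clearing denominators and rescaling, we therefore find such $f_h$, and $a_{ih}\in\Lambda$, with
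\[
\Bigl|\sum_{i,h}a_{ih}f_hb^i\Bigr|<1,\qquad\max|a_{ih}|=1 .
\]
Let $f\in\kappa[[\xi]]$ be the reduction of $Tg/g$. Reducing coefficients gives a nontrivial algebraic equation for $f\circ\Gamma$ over $\kappa(f_1,\dots,f_e)$. For $L$-embeddings $\iota_0,\dots,\iota_e\colon\kappa\to\Bbbk'$, the $e+1$ series $(\iota_if)\circ\Gamma$ are then algebraic over $\Bbbk'(f_1,\dots,f_e)$. So they are algebraically dependent over $\Bbbk'$. By Step 1, so are the $\iota_if$.
\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{p:spec}}]
Let $J$ be a large isotropic ideal for $r_u$. Let $O$ be the valuation ring of $\Lambda$ and $\mathfrak m$ its maximal ideal. Put $A_l=\Lambda[[y]]/(J+(y)^l)$, and let $P_l$ and $N_l$ be the image and kernel of
\[
O[y]\to A_l,\qquad f(y)\mapsto f(u+y).
\]
The kernel contains each $(y_i-u_i)^l$. So $P_l$ is a finitely generated torsion-free $O$-module, and hence is free of rank $\dim A_l$.

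Let $\widetilde J_l\subset\kappa[[y]]$ be generated by the reduction of $N_l$. This reduction contains each $y_i^l$, so $\widetilde J_l$ has colength $\dim A_l$, which tends to infinity. The ideals $\widetilde J_l$ decrease, and they are CR because $Du=0$.

The partial sums of $r(u+y,u^*+\eta)$ tend to zero in the finite-dimensional space $A_l\otimes A_l^*$. They thus eventually lie in $\mathfrak m(P_l\otimes_OP_l^*)$. So all long truncations of $r$, and hence $r$ itself, belong to $(\widetilde J_l,\widetilde J_l^*)$.

The ideal $\widetilde J=\bigcap_l\widetilde J_l$ is large and CR. By Chevalley's lemma, for every $k$ we have $\widetilde J_l\subset\widetilde J+(y)^k$ when $l$ is large. By Krull's theorem, $r\in(\widetilde J,\widetilde J^*)$.
\end{proof}

\section{From isotropic ideals to deformations}\label{s:desc}

We now return from abstract fields to points of $M$.

\begin{prop}\label{p:desc}
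Let $r$ be the series \eqref{e:r} attached to $H$, and let $\kappa$ be a $*$-field with an $S$-ordering. If $r$ has a large isotropic ideal in $\kappa[[y]]$, then $H$ is not generically inflexible.
\end{prop}

\begin{proof}
We may replace $\kappa$ by $R(i)$, where $R$ is the real closure of its fixed field. The derivations extend uniquely. Let $L_0\subset L$ be a countable subfield, stable under the $\partial_j$ and $*$, that contains $i$, the $x_j$, the $Z_j$ and the coefficients of $r$. Call a subfield of $\kappa$ \emph{small} if it is generated over $L_0$ by finitely many elements of $R$ and all their derivatives.

\emph{Step 1: a curve over a small field.} Let $J$ be large and isotropic. By Noetherianity, finitely many of the $D^\alpha c_\beta$ generate $J^\perp$. So $J^\perp$ is generated over a small field $F$, and then so is $J^{\perp\perp}$. By Lemma~\ref{l:ideals}, $J^{\perp\perp}$ is large and isotropic, and is generated by an ideal $J_0\subset F_0[[y]]$, where $F_0=F\cap\ker D$.

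Choose a prime containing $J_0$ whose quotient ring has dimension one. The normalization of this ring is $F_1[[s]]$, with $F_1$ finite over $F_0$. We may take $F_1\subset\kappa$, and then $DF_1=0$. Enlarge $F$ to a small field containing $F_1$. We obtain a nonzero $\gamma\in sF[[s]]^{N'}$ with
\begin{equation}\label{e:gamma}
D\gamma=0,\qquad r\bigl(\gamma(s),\gamma^*(s')\bigr)=0 .
\end{equation}

\emph{Step 2: the structure of $F$.} Let $F'$ and $L_0'$ be the fixed fields of $F$ and $L_0$. Then $F'$ is purely transcendental, of at most countable degree, over a finitely generated extension $F''$ of $L_0'$.

To see this classical fact, list the derivatives $\partial^\alpha b_j$ of the generators by $|\alpha|$, then by $j$, then lexicographically. Suppose one of them is algebraic over the field generated by its predecessors. Differentiating its minimal polynomial shows that each of its proper derivatives lies in the field generated by its own predecessors. By Dickson's lemma, all but finitely many terms of the list therefore either add nothing or are transcendental over their predecessors.

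Write $F''=L_0'(a_1,\dots,a_e,b)$, with $a$ a transcendence basis and $P(a,b)=0$ for an irreducible polynomial $P(A,B)$ over $L_0'$.

\emph{Step 3: specialization.} For $x$ outside a meagre subset of $W$, evaluation at $x$ is defined and injective on $L_0$. The system
\[
P=0,\qquad\partial P/\partial B\ne0
\]
has a solution in $R$. By the Tarski--Seidenberg theorem, its solvability is decided by the signs of finitely many elements of $L_0'$. Since we have an $S$-ordering, these signs are realized on a nonempty open set $S'\subset S$.

Fix $x\in S'$ outside the meagre set. The specialized system has a real solution. By the implicit function theorem, it has one whose $A$-components are algebraically independent over the countable field of values of $L_0'$ at $x$. So evaluation at $x$ extends to an embedding $F''\to\R$, and by Step 2 to an embedding $F'\to\R$. We obtain an embedding $\chi\colon F\to\C$ that takes $*$ to complex conjugation.

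The homomorphism $\chi\circ T\colon F\to\C[[\xi]]$ respects conjugation and sends each element of $L_0$ to its Taylor series at $x$. Since evaluation is injective on $L_0$, the map $\pi$ has rank $m$ at $x$, and so parametrizes $M$ near $q=\pi(x)$. By \eqref{e:taylor}, $\chi\circ T$ sends the coefficients of $\gamma$ to restrictions to $M$ of formal power series in $Z-q$. Hence
\[
U=H+(\chi\circ T)\gamma
\]
is a formal map at $(q,0)$ with $U(Z,0)=H(Z)$. It sends $M\times\C$ into $M'$ by \eqref{e:gamma}, and $U(q,s)=H(q)+\chi\gamma(s)$ is not constant.

Thus $H$ is flexible at $\pi(x)$ for all $x$ in a residual subset of $S'$. By Baire's theorem, these points $\pi(x)$ meet every dense open subset of $M$.
\end{proof}

\section{Resolution of the source and proofs of the main results}\label{s:final}

\subsection{The resolution}
Let $Q=(0,\infty)^m$.

\begin{lem}\label{l:res}
Let $(p_\nu)$ be a sequence in a compact set $K\subset\overline M$. After passing to a subsequence, there are a real-analytic map $\pi\colon\R^m\to\Omega$ of generic rank $m$ with $\pi(Q)\subset M$, and a convergent sequence $a_\nu\in\overline Q$ with $\pi(a_\nu)=p_\nu$.
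\end{lem}

\begin{proof}
By the uniformization theorem \cite[Theorem 0.1]{BM}, $\overline M$ is the image of a proper real-analytic map $\varphi\colon Y\to\Omega$, where $Y$ is an $m$-dimensional manifold. Let $Y_0$ be the set of points of $\varphi^{-1}(M)$ at which $\varphi$ has rank $m$. It is open and subanalytic. By Sard's theorem and properness, $\varphi(\overline{Y_0})=\overline M$.

The rectilinearization theorem \cite[Theorem 0.2]{BM} gives finitely many real-analytic maps $\psi_i\colon\R^m\to Y$ and compact sets $C_i\subset\R^m$ with two properties. The sets $\psi_i(C_i)$ cover a neighbourhood of $\varphi^{-1}(K)$, and each $\psi_i^{-1}(Y_0)$ is a union of quadrants, that is, of sets defined by prescribing the signs of the coordinates.

The critical values of the $\psi_i$ and the images of the coordinate hyperplanes form a null set. Hence each point of $\overline{Y_0}\cap\varphi^{-1}(K)$ lies in some $\psi_i(C_i\cap\overline{Q'})$, where $\psi_i$ has generic rank $m$ and $Q'\subset\psi_i^{-1}(Y_0)$ is an open orthant. One pair $(i,Q')$ serves for infinitely many $\nu$. Take $\pi=\varphi\circ\psi_i$, after changing signs of coordinates.
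\end{proof}

Fix such $\pi$ and $a_\nu\to a$, and a nonprincipal ultrafilter on the indices. From now on, ``almost all'' and limits in $\nu$ refer to this ultrafilter.

Let $\mathfrak p$ be the prime ideal of germs of real-analytic functions at $a$ that vanish at almost all $a_\nu$. Choose a maximal family $\eps=(\eps_j)$ of real elements of $\mathfrak p$ that includes all the $x_k$ lying in $\mathfrak p$ and has independent differentials at almost all $a_\nu$. Complete it by some of the $x_k$, denoted by $\lambda=(\lambda_j)$, so that the Jacobian $\mathcal J$ of $(\lambda,\eps)$ is not in $\mathfrak p$.

By maximality, the analytic vector fields $\mathcal J\,\partial/\partial\lambda_j$ preserve $\mathfrak p$. Since $\mathfrak p$ is finitely generated, each of its elements therefore vanishes on $\{\eps=0\}$ near $a_\nu$, for almost all $\nu$.

Take a small ball $W$ about $a$, and put $S=W\cap Q$. This defines a chart and a field $L$. The semianalytic manifold $W\cap\{\eps=0,\ \mathcal J\ne0\}$ has finitely many components, and one of them, $\Sigma$, contains almost all $a_\nu$. By the identity theorem, a real-analytic function on $W$ vanishes on $\Sigma$ exactly when its germ lies in $\mathfrak p$.

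At $a_\nu$ we use the coordinates $\eps$ and $\delta=\lambda-\lambda(a_\nu)$. Let $f\ne0$ be real-analytic on $W$, and let $k$ be the least order of an $\eps$-derivative of $f$ that does not vanish identically on $\Sigma$. By the above, for almost all $\nu$,
\begin{equation}\label{e:std}
f\in(\eps)^k\,\C[[\delta,\eps]],\quad\text{and $f$ contains a monomial $\eps^\alpha$ with $|\alpha|=k$.}
\end{equation}

\subsection{The limit fields}\label{ss:limit}
Suppose given nonzero vectors $u_\nu\in\C[[\delta,\eps]]^{N'}$ whose orders $o_\nu$ tend to infinity. We define a monomial valuation $v_\nu$ on the fraction field $\mathcal K_\nu$ of $\C[[\delta,\eps]]$. Each $\eps_j$ gets weight $1$, and the $\delta_j$ get weights in $[0,1]$ chosen as follows. We write $h_\nu$ for the least valuation of a component of $u_\nu$.

\emph{Case 1: the order of $u_\nu$ in $\eps$ tends to infinity.} Give the $\delta_j$ weight $0$. Put $\mu_\nu=h_\nu$ and $X=\sum\eps_j\,\partial/\partial\eps_j$.

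\emph{Case 2: the order of $u_\nu$ in $\eps$ is bounded for almost all $\nu$.} Fix $\Q$-linearly independent numbers $\omega_j\in[1/2,1]$, and give $\delta_j$ the weight $\theta\omega_j$. The least weight of a monomial of $u_\nu$ is an increasing, concave, piecewise linear function of $\theta\in[0,1]$. It is bounded at $\theta=0$, and is at least $o_\nu/2$ at $\theta=1$. So on some interval it is linear, with values and slope at least $o_\nu/4$.

Choose $\theta=\theta_\nu$ in the interior of this interval, with every $\theta_\nu\omega_j$ irrational. All monomials $\delta^I\eps^\alpha$ of least weight in $u_\nu$ then have $\omega\cdot I$ equal to the slope. So they have the same $I=I_\nu$, and $|I_\nu|\ge o_\nu/4$. After renumbering, the first entry $\mu_\nu$ of $I_\nu$ tends to infinity. Put $X=\partial/\partial\lambda_1$.

\smallskip
In both cases $h_\nu\to\infty$ and $\mu_\nu\to\infty$. Let $g_\nu$ be a component of $u_\nu$ of valuation $h_\nu$, with the same index for almost all $\nu$.

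Order the monomials by weight, then by degree, then lexicographically. Call a real series positive if its least monomial has a positive coefficient. This orders the fixed field of $\mathcal K_\nu$, compatibly with $v_\nu$. Every $x_k$ is positive for almost all $\nu$, because either $x_k(a_\nu)>0$ or $x_k$ is one of the $\eps_j$. Finitely many positive convergent series are simultaneously positive at points arbitrarily near $a_\nu$: substitute suitable powers of a small positive number for the $\delta_j$ and $\eps_j$. Including the $x_k$ among these series, we may take the points in $Q$.

Let $\mathcal K$ be the ultraproduct of the $\mathcal K_\nu$. It is a $*$-field with an $S$-ordering, and it has a valuation $v$ with values in the ultrapower of $\R$. The $\partial_j$ lower $v$ by at most $1$, and $v(L^\times)\subset\mathbb Z$ by \eqref{e:std}. Let $u,g,\mu,\delta_1$ denote the classes of the corresponding sequences. By construction, for all $k\ge0$,
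\begin{equation}\label{e:exp}
\begin{aligned}
v\bigl(X^kg/g-\mu^k\bigr)&>0&&\text{in Case 1},\\
v\bigl(\delta_1^kX^kg/g-\mu(\mu-1)\cdots(\mu-k+1)\bigr)&>0&&\text{in Case 2}.
\end{aligned}
\end{equation}

We shall use two fields $\Lambda$ of the type considered in \S\ref{s:refl}.
\begin{itemize}
\item[(I)] For $f=(f_\nu)\in\mathcal K$ put $w(f)=\lim v_\nu(f_\nu)/h_\nu\in[-\infty,\infty]$. Let $\Lambda$ be the completion of the field $\{w>-\infty\}/\{w=\infty\}$ for the absolute value $\exp(-w)$. Since $h_\nu\to\infty$, it is trivial on $L$ and $|\partial_jf|\le|f|$. The residue field $\kappa=\{w\ge0\}/\{w>0\}$ inherits the valuation $v$ and the $S$-ordering.
\item[(II)] Let $\Lambda=\kappa=\mathcal K$, with the trivial absolute value.
\end{itemize}
In either setting, $\mu$, $\delta_1$ and the quotients $\partial^\alpha g/g$ define elements of $\kappa$, and \eqref{e:exp} holds in $\kappa$.

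\begin{prop}\label{p:infinite}
In both settings, the reduction of $Tg/g$ in $\kappa[[\xi]]$ does not have finite rank.
\end{prop}

\begin{proof}
Put $\zeta=\mu$ in Case 1 and $\zeta=\delta_1$ in Case 2. We first show that
\begin{equation}\label{e:gauss}
v\Bigl(\sum_kf_k\zeta^k\Bigr)=\min_k\bigl(v(f_k)+kv(\zeta)\bigr),\qquad f_k\in L .
\end{equation}
In Case 2 the nonzero terms have distinct valuations, because $v(L^\times)\subset\mathbb Z$ and $v(\delta_1)$ is irrational.

In Case 1 we may assume that the $f_k$ are real-analytic on $W$. Let $l=\min v(f_k)$. If \eqref{e:gauss} fails, then for $|\alpha|=l$ and almost all $\nu$, the function $\sum_k\mu_\nu^k\,\partial_\eps^\alpha f_k$ vanishes on $\Sigma$ near $a_\nu$, and hence on all of $\Sigma$. This happens for infinitely many values of $\mu_\nu$. So all these $\partial_\eps^\alpha f_k$ vanish on $\Sigma$, contradicting the choice of $l$.

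By \eqref{e:gauss}, for each $c\in\C^\times$ the substitution $\zeta\mapsto c\zeta$ is an $L$-automorphism of the valued field $L(\zeta)$. Given $e$, choose $\Q$-linearly independent $c_0,\dots,c_e\in\C$. Valued extensions of a valued field can be amalgamated. So there are a valued field $\Bbbk'\supset L(\zeta)$ and $L$-embeddings of valued fields $\iota_i\colon\kappa\to\Bbbk'$ with $\iota_i\zeta=c_i\zeta$.

The series
\[
F(\tau)=\sum_k\frac{X^kg}{g}\,\frac{\tau^k}{k!}\in\kappa[[\tau]]
\]
is the reduction of $Tg/g$ composed with the formal curve $\exp(\tau X)x-x$, whose coefficients lie in $L$. It therefore suffices to show that $\iota_0F,\dots,\iota_eF$ are algebraically independent over $\Bbbk'$.

Let $\mu_i$ be the residue of $\iota_i\mu$ in the residue field $\Bbbk''$ of $\Bbbk'$. It is not rational, since $\mu_\nu\to\infty$ and $v_\nu$ is trivial on constants. We now apply \eqref{e:exp}.
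\begin{itemize}
\item In Case 1, $\iota_iF$ has integral coefficients and reduces to $\exp(\mu_i\tau)$. Here $\mu_i=c_i\mu_0/c_0$, so the $\mu_i$ are $\Q$-linearly independent.
\item In Case 2, $(\iota_iF)(\delta_1\tau)$ has integral coefficients and reduces to $(1+\tau/c_i)^{\mu_i}$.
\end{itemize}
Consider a nontrivial Laurent monomial in these reductions. Its logarithmic derivative is a nonzero constant in Case 1, and a rational function with a nonintegral residue in Case 2. So the monomial is not in $\Bbbk''(\tau)$. By the Kolchin--Ostrowski theorem \cite{K}, series with rational logarithmic derivatives are algebraically independent over $\Bbbk''(\tau)$ unless such a monomial is rational. Thus the reductions are algebraically independent. A relation over $\Bbbk'$, normalized to have integral coefficients one of which is a unit, would reduce to a nontrivial relation between them. This completes the proof.
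\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Assume that (ii) holds and that $U$ is a deformation of $H$ at some $q\in M$. The nonzero series $U-H$ is divisible by only finitely many of the nonassociate primes $s-(Z_1-q_1)^l$. So for large $l$, the formal map $U(Z,(Z_1-q_1)^l)$ differs from $H$. It sends $M$ into $M'$ and has the same $(l-1)$-jet as $H$ at $q$, a contradiction. Thus $H$ is nowhere flexible, and (i) holds.

Assume now that (ii) fails. Then there are $p_\nu\in K$ and formal maps $G_\nu\ne H$ at $p_\nu$, sending $M$ into $M'$, with $j^\nu_{p_\nu}G_\nu=j^\nu_{p_\nu}H$. Apply Lemma~\ref{l:res}, take $W$ small enough for \eqref{e:r} to be defined, and put
\[
u_\nu=(G_\nu-H)\circ\pi\in\C[[x-a_\nu]]^{N'} .
\]
These vectors are nonzero, because the $dZ_j$ are independent over $L$. Their orders tend to infinity, and $Du_\nu=0$. Testing on the rays $a_\nu+\tau b$ with $b\in Q$ gives $r(u_\nu,u_\nu^*)=0$.

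We use setting (I) of \S\ref{ss:limit}, in which $|u|=|g|=\exp(-1)$. The terms of $r$ of degree less than $l$, evaluated at $(u_\nu,u_\nu^*)$, add up to a series of valuation at least $lh_\nu$. Hence $r(u,u^*)=0$ in $\Lambda$, and $u$ is a solution.

By Propositions~\ref{p:rank} and~\ref{p:infinite}, $u$ is not firm. By Proposition~\ref{p:spec}, $r$ has a large isotropic ideal in $\kappa[[y]]$. By Proposition~\ref{p:desc}, (i) fails. \qed

\subsection{Proofs of the corollaries and of Theorem~\ref{t:alg}}

\begin{proof}[Proof of Corollary~{\rm\ref{c:aut}}]
The finitely nondegenerate points form a dense open subset of $M$ \cite{BER1}. At such a point $q$, the vectors $D^\alpha\partial_Z\rho_j$ span $\C^N$, where the $\rho_j$ are defining functions of $M$ and $D$ is a local basis of CR vector fields.

Let $U=Z+s^lb(Z)+\cdots$, with $b\ne0$, be a deformation of the identity at $q$, with target $X$. The coefficient of $s^l$ in $\rho_j(U,\overline U)$ gives $b\cdot\partial_Z\rho_j=0$ on $M$. Applying the $D^\alpha$ gives $b=0$, a contradiction. So Theorem~\ref{t:main} applies to the identity with $M'=X$. If $H_1$ and $H_2$ preserve $X$ and have the same $k$-jet, take $G=H_2^{-1}\circ H_1$.
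\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{c:curves}}]
The set $\mathcal E$ is closed and semianalytic, and it coincides with the set of points of infinite D'Angelo type \cite{ARS}. In particular it contains every point through which there passes a nonconstant formal curve in $M'$. So $M_1=M\setminus H^{-1}(\mathcal E)$ satisfies (A), and $H$ is nowhere flexible on $M_1$. By assumption $p\in\overline{M_1}$. Apply Theorem~\ref{t:main} to $M_1$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t:alg}}]
Suppose there are generically inflexible germs $G_\nu\ne G_\nu'$ at $p_\nu\in K$ with the same $\nu$-jet. Apply Lemma~\ref{l:res}, and use setting (II) of \S\ref{ss:limit} with $u_\nu=(G_\nu-G'_\nu)\circ\pi$. Let $r=\rho'$ be a real polynomial defining $M'$, of degree $e$. The classes of $(G_\nu\circ\pi)$ and $(G_\nu'\circ\pi)$ in $\mathcal K^{N'}$ are solutions. By Propositions~\ref{p:rank} and~\ref{p:infinite}, one of them, say $b=(G_\nu\circ\pi)$, is not firm.

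Let $J$ be a large isotropic ideal for $r_b$. After replacing $J$ by $J^{\perp\perp}$, we may assume that it is generated by a basis $P_1,\dots,P_l$ of a $D$-stable space of polynomials of degree at most $e$. By faithful flatness of completion, isotropy is expressed by a polynomial identity
\[
(1+C)\,r_b=\sum_iA_iP_i(y)+\sum_iB_iP_i^*(\eta),\qquad C(0,0)=0 .
\]
This identity, and the linear relations expressing $D$-stability, hold in $\mathcal K_\nu$ for almost all $\nu$. So representatives of the $P_i$ generate ideals $J_\nu\subset\mathcal K_\nu[[y]]$ that are isotropic for the series attached to $G_\nu$.

For each $k$, the ideals $J_\nu+(y)^k$ and $J+(y)^k$ have the same colength for almost all $\nu$. By B\'ezout's inequality, the colength of $J_\nu$ is at most $e^{N'}$ if it is finite. Hence $J_\nu$ is large for almost all $\nu$.

Fix such a $\nu$, and restrict $\pi$ to a small ball $W_\nu$ about $a_\nu$. For this chart, $\mathcal K_\nu$ is a $*$-field with a $(W_\nu\cap Q)$-ordering. By Proposition~\ref{p:desc}, the germ $G_\nu$ is not generically inflexible, a contradiction.
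\end{proof}

\subsection{Sharpness}
The density of minimal points cannot be dropped from (A). If it fails, then near some $q\in M$ there is a nonconstant holomorphic function $f$ that is real on $M$ and vanishes at $q$ \cite{BER1}. The zero map into $M'=\R\subset\C$ is nowhere flexible, but the maps $f^l$ are tangent to it to arbitrarily high order.

The last example shows that algebraicity cannot be dropped from Theorem~\ref{t:alg}.

\begin{exa}\label{ex}
In $\C^3$, consider
\[
M=\bigl\{\operatorname{Im}z_2=|z_1|^2,\ \ \operatorname{Im}\bigl(z_3e^{-i|z_1|^4}\bigr)=0\bigr\}.
\]
This is a connected generic submanifold. It is minimal where $z_3\ne0$, since there it is locally equivalent to $\{\operatorname{Im}z_2=|z_1|^2,\ \operatorname{Im}z_3=|z_1|^4\}$. It lies in the hypersurface
\[
M'=\Bigl\{\operatorname{Im}z_2=|z_1|^2+\bigl(\operatorname{Im}(z_3e^{-i|z_1|^4})\bigr)^2\Bigr\},
\]
which is strictly pseudoconvex near $0$. For an integer $l\ge1$ and $c\in\R$, the map
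\[
H_{l,c}(z)=\bigl(l^{1/4}z_1,\ l^{1/2}z_2,\ c\,z_3^l\bigr)
\]
sends $M$ into $M\subset M'$. Its germ at $0$ is nowhere flexible, because $M'$ contains no formal curve near $0$. The maps $H_{l,1}$ and $H_{l,2}$ are distinct and have the same $(l-1)$-jet at $0$. So each of these maps is determined by a finite jet, but no single order works for all of them.
\end{exa}

\end{document}
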